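\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{defi}{\medskip\noindent{\sc Definition}. }{\medskip}
\newenvironment{notas}{\medskip\noindent{\sc Notations}. }{\medskip}
\newenvironment{remks}{\noindent{\sc Remarks}. }{\medskip}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\Q{\mathbb{Q}}
\def\ca{{\mathcal A}}
\def\cd{{\mathcal D}}
\def\cg{{\mathcal G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Irrational edges of stable norms]{On the irrational edges of the stable norm and of Mather's $\beta$-function for smooth tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a symplectic twist map, an irrational rotation number determines the cohomology class of the weak K.A.M. solutions. We prove that this fails for $C^\infty$ systems as soon as one degree of freedom is added. For every $n\geq3$ and almost every $2$-plane $\Pi\subset\R^n$, we construct a smooth Riemannian metric on $\T^n$ whose stable norm is linear on a prescribed sector of $\Pi$ and, inside this sector, is differentiable in no direction outside $\Pi$. In particular, the stable norm of a smooth $3$-torus can have corners in a continuum of totally irrational directions. By theorems of Mather, Bangert and Burago-Ivanov-Kleiner, both the dimension of the torus and the size of the corners are optimal.
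\end{abstract}

\maketitle

\section{Introduction and Main Results.}

Aubry-Mather theory describes the minimizing orbits of the symplectic twist maps of the annulus (see \cite{ALD}, \cite{Mat82}). J.~Mather extended it in \cite{Mat91} to Tonelli Lagrangians in any dimension. A.~Fathi's weak K.A.M. theory \cite{Fa} then attached to every cohomology class $c$ some solutions of the Hamilton-Jacobi equation, whose pseudographs carry the minimizing measures. The rotation vectors of these measures are the $\omega$ such that $c\in\partial\beta(\omega)$, where $\beta$ is the minimal average action.

For twist maps, M.-C.~Arnaud and M.~Zavidovique proved in \cite{AZ} that the weak K.A.M. solutions can be chosen continuously in $c$, and that their pseudographs are ordered by the rotation numbers. Their proof starts from a theorem of Mather \cite{Mat90}: $\beta$ is differentiable at every irrational number, so that an irrational rotation number belongs to only one cohomology class. V.~Bangert obtained the same result for the geodesics of $2$-tori in \cite{Ban}, and its analogue for minimal hypersurfaces holds in every dimension (see \cite{CGN}). For orbits with more degrees of freedom, two questions come first:
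\begin{enumerate}
\item\label{Q1} does a totally irrational rotation vector of a smooth system still determine the cohomology class, at least in the next dimension?
\item\label{Q2} if not, how large can the set of classes that share this vector be?
\end{enumerate}
We state them for geodesic flows, where $\beta$ is half the square of a norm.

\begin{defi}
Let $g$ be a Riemannian metric on $\T^n=\R^n/\Z^n$.
\begin{itemize}
\item The {\em stable norm} is the norm on $\R^n$ such that, for $z\in\Z^n$, $\|z\|$ is the limit of $\frac1N$ times the minimal length of a loop in the class $Nz$.
\item For $h\neq0$, we denote by $\cd(h)$ the set of the $z\in\R^n$ such that $s\mapsto\|h+sz\|$ is differentiable at $0$. It is a linear subspace that contains $h$, and its codimension is the dimension of the subdifferential of the norm at $h$.
\item A vector is {\em totally irrational} if its coordinates are independent over $\Q$.
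\end{itemize}
\end{defi}

D.~Burago, S.~Ivanov and B.~Kleiner proved in \cite{BIK} that, for a smooth metric,
\begin{equation}\label{EBIK}
\dim\cd(h)\geq2\quad\text{whenever $h$ is totally irrational.}
\end{equation}
They also gave examples with $\cd(h)\neq\R^n$ at a totally irrational $h$. These examples have finite smoothness, in a dimension that grows with the smoothness. Question (\ref{Q1}) is part of the Differentiability Problem discussed by D.~Massart in \cite{Mas13}. We answer both questions: (\ref{EBIK}) cannot be improved in any dimension, even for $C^\infty$ metrics.

\begin{defi}
Let $n\geq3$. A linear $2$-plane $\Pi\subset\R^n$ is {\em Diophantine} if there exists $\gamma_0>0$ such that
$$\forall z\in\Z^n\setminus\{0\},\quad \dist(z,\Pi)\geq\gamma_0\,|z|^{-\frac2{n-2}}\log^{-2}(1+|z|).$$
\end{defi}

Almost every plane is Diophantine, and all but countably many directions of such a plane are totally irrational (Appendix \ref{AppA}). An example in $\R^3$ is $\{z_1+2^{1/3}z_2+4^{1/3}z_3=0\}$.

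\begin{theorem}\label{Tmain}
Let $n\geq3$ and let $(h^1,h^2)$ be a basis of a Diophantine plane $\Pi\subset\R^n$. There exist a $C^\infty$ Riemannian metric on $\T^n$, a linear form $t$ on $\R^n$ and $\kappa>0$ such that
\begin{itemize}
\item $\|z\|\geq t(z)+\kappa\dist(z,\Pi)$ for every $z\in\R^n$;
\item $\|h\|=t(h)$ for every $h$ in the sector $\R_+h^1+\R_+h^2$.
\end{itemize}
In particular, $\cd(h)=\Pi$ for every $h$ in the interior of this sector.
\end{theorem}

\begin{remks}
\begin{enumerate}
\item For $n=3$, the unit ball has a sharp straight edge that lies in a plane containing no rational direction.
\item The examples of \cite{BIK} have a quotient Aubry set that is not totally disconnected (see \cite{Sor}). This cannot happen for a smooth metric on $\T^3$, by \cite{Mat03} and \cite{FFR}, so another mechanism is needed. Ours is arithmetic. It is related to the thin $\alpha\beta$-sets of Y.~Katznelson \cite{Katz}, i.e. closed subsets of the circle in which one can walk forever with two irrational steps (see also \cite{FX}).
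\end{enumerate}
\end{remks}

The following statement answers questions (\ref{Q1}) and (\ref{Q2}).

\begin{cor}\label{Call}
Let $n\geq2$. For almost every $h\in\R^n$, the values taken by $\dim\cd(h)$ when $g$ ranges over the $C^\infty$ metrics of $\T^n$ are exactly $2,3,\dots,n$. Hence the stable norms of all the smooth $n$-tori are differentiable at all the totally irrational vectors if and only if $n=2$.
\end{cor}

Twist maps correspond to time-periodic Lagrangians on $\T$. On $\T^d$ we obtain the following.

\begin{cor}\label{Clag}
Let $d\geq2$. For almost every $\omega\in\R^d$, there exists a $C^\infty$ Tonelli Lagrangian $L(t,x,v)=\frac12|v-X(t,x)|^2+V(t,x)$ on $\T^d$, $1$-periodic in time, such that the set $\partial\beta(\omega)$ of the cohomology classes with rotation vector $\omega$ has dimension $d-1$.
\end{cor}

\begin{remks}
\begin{enumerate}
\item To our knowledge, differentiability at the totally irrational classes was announced for time-periodic Lagrangians on surfaces in the preprint \cite{Mas09}, which predates \cite{Mas13}. Corollary \ref{Clag} with $d=2$ is incompatible with such a statement.
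\item We do not know if the metric can be real-analytic, nor if every direction of $\R^3$ is a corner for some smooth metric.
\end{enumerate}
\end{remks}

Here is the heuristic behind the proof. Let $m=n-2$. The best integer vectors of length $T$ are at distance $T^{-2/m}$ from $\Pi$. We want orbits made of such vectors at every scale, and we want a jump between two strands to cost more than it gains in the directions normal to $\Pi$. The $T$ strands cut a transversal of dimension $m+1$ in small cells. A smooth function can forbid the gaps between the cells only if the cells are frequently stretched in one direction. The remaining $m$ directions allow a spacing $T^{-1/m}$, and a jump then costs $T^{-2/m}$. The two exponents are equal. We win a subpolynomial factor by stretching the cells a little less than completely, which is still compatible with $C^\infty$ regularity.

Several ingredients are borrowed. Metrics that force the geodesics into prescribed tubes go back to G.~Hedlund \cite{Hed}. Encoding digits in the coordinates of a diffeomorphism is an idea of C.~Moore \cite{Moo}, and erasing an intermediate result by computing it again is due to C.~Bennett \cite{Ben}. Hierarchies in which each level simulates the next one appear in \cite{Gacs} and \cite{DRS}. Infinite sequences of smaller and smaller perturbations are used in \cite{AK}, and compositions of shears in \cite{Tur}.

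The paper is organized as follows.
\begin{itemize}
\item Section \ref{Sarith} builds integer vectors close to $\Pi$ at every scale, each one being a sum of vectors of the previous scale;
\item Section \ref{Sshears} builds smooth shears whose orbits spell out these sums;
\item Section \ref{Schains} studies the pseudo-orbits of the shears and contains the main estimate;
\item Theorem \ref{Tmain} is proved in Section \ref{Sproof} and its corollaries in Section \ref{Scor};
\item Appendices \ref{AppA} and \ref{AppB} contain two standard facts.
\end{itemize}

\section{Diophantine planes and substitutions}\label{Sarith}

\subsection{The setting}
In Sections \ref{Sarith} to \ref{Schains}, we fix a Diophantine plane $\Pi$ and a vector $h\in\Pi$.

\begin{notas}
\begin{itemize}
\item $m=n-2$, $d=n-1$, $b=11m+9$, $\tau=2n^2$ and $p=7\tau+m$;
\item $E=\{-b,\dots,b\}^n$ is the set of {\em letters} and $B=2n\,\sharp E+1$;
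\item $z^\parallel$ and $z^\perp$ are the orthogonal projections of $z\in\R^n$ on $\Pi$ and $\Pi^\perp$;
\item $k_0$ is a large integer that depends only on $n$ and $\Pi$, and the integers $k\geq k_0$ are called {\em levels};
\item $C$ denotes constants that depend neither on the level nor on the orbit or curve under consideration.
\end{itemize}
\end{notas}

For every level $k$, we put
$$N_{k,0}=1+bk^p,\qquad Z_k=2^k\,b\,m!\,N_{k,0},\qquad N_{k,i}=1+iZ_k\quad(1\leq i\leq m).$$
The $N_{k,i}$ are congruent to $1$ modulo $b$. They are pairwise coprime, because a prime that divides two of them divides $Z_k$ and some $1+iZ_k$. Hence the group
$$\ca_k=\prod_{i=0}^m\Z/N_{k,i}\Z$$
is cyclic and generated by ${\bf 1}=(1,\dots,1)$. We represent its elements by digits $0\leq a_i<N_{k,i}$ and we denote its cardinality by $r_k$. We also put
$$P_k=\prod_{k_0\leq j<k}r_j,\qquad T_k=b^{k-k_0}P_k,\qquad \Lambda_k=2^{k_0}\prod_{k_0\leq j<k}r_j\,j^{-7\tau}.$$
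Then $P_k\equiv1$ modulo $b$. For $k_0$ large we have $k^pZ_k^m\leq r_k\leq e^{nk}$. Therefore $(\Lambda_k)$ is increasing and
\begin{equation}\label{ELambda}
\log\Lambda_k\leq k^3,\qquad \Lambda_k^{2/m}\geq\prod_{k_0\leq j<k}j^2Z_j^2.
\end{equation}

\subsection{Vectors and words}
We use the norms given by
$$\|z\|_k^2=\Lambda_k^{-2}|z^\parallel|^2+\Lambda_k^{4/m}|z^\perp|^2 .$$

\begin{lemma}\label{Lbasis}
There exists a basis $(e^k_1,\dots,e^k_n)$ of $\Z^n$ such that $\|e^k_i\|_k\leq k^{3\tau}$ and such that the coordinates of every $z\in\R^n$ in this basis are bounded by $k^{3\tau}\|z\|_k$.
\end{lemma}

\begin{proof}
The norm $\|\cdot\|_k$ is the Euclidean norm composed with a linear map of determinant $1$. If $z\in\Z^n\setminus\{0\}$ and $\|z\|_k\leq1$, then $|z|\leq\Lambda_k$ and
$$\|z\|_k\geq\Lambda_k^{2/m}|z^\perp|\geq\gamma_0\log^{-2}(1+\Lambda_k).$$
Thus the first minimum of $\Z^n$ is at least $k^{-6}/C$. By Minkowski's second theorem, the last minimum is at most $Ck^{6(n-1)}$. A lattice has a basis whose vectors are at most $n$ times longer than its last minimum (see \cite{Cas}). By Cramer's rule and Hadamard's inequality, the coordinates of $z$ in such a basis are bounded by $Ck^{6(n-1)^2}\|z\|_k$. Here $C$ depends only on $n$ and $\Pi$, and $3\tau=6n^2$, so the lemma holds for $k_0$ large.
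\end{proof}

Let $z_k\in\Z^n$ be obtained by rounding the coordinates of $T_kh/b$ in the basis $e^k$ to the nearest integers. The {\em vector} of the letter $\eps\in E$ at level $k$ is
$$v_k(\eps)=bz_k+\eps\cdot e^k,\qquad\text{where }\ \eps\cdot e^k=\sum_i\eps_ie_i^k.$$
The coordinates of $v_k(\eps)-T_kh$ are bounded by $2b$. As $h^\perp=0$, this gives
\begin{equation}\label{Evect}
|v_k(\eps)^\perp|\leq\Delta_k:=2nb\,k^{3\tau}\Lambda_k^{-2/m},\qquad |v_k(\eps)-T_kh|\leq2nb\,k^{3\tau}\Lambda_k=o(T_k).
\end{equation}

\begin{lemma}\label{Lword}
There exist maps $\Psi_k:E\times\ca_k\to E$ and $\cl_{k,i}:\Z/N_{k,i}\Z\to\{0,\dots,B-1\}$ such that
\begin{equation}\label{Eword}
\forall\eps\in E,\quad\sum_{a\in\ca_k}v_k\big(\Psi_k(\eps,a)\big)=z_{k+1}+\eps\cdot e^{k+1},
\end{equation}
and such that $\Psi_k(\eps,a)$ depends only on $\eps$, $a_0$ and $\cl_{k,1}(a_1),\dots,\cl_{k,m}(a_m)$.
\end{lemma}

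\begin{proof}
Let $\xi_1,\dots,\xi_n$ be the coordinates in the basis $e^k$ of the integer vector
$$z_{k+1}+\eps\cdot e^{k+1}-r_kbz_k=\Big(z_{k+1}+\eps\cdot e^{k+1}-\frac{T_{k+1}}bh\Big)+r_k\big(T_kh-bz_k\big).$$
The first term on the right has $\|\cdot\|_{k+1}$-norm at most $n(b+1)(k+1)^{3\tau}$. Moreover $\|\cdot\|_k\leq r_kk^{-7\tau}\|\cdot\|_{k+1}$. By Lemma \ref{Lbasis}, the coordinates of this term in the basis $e^k$ are bounded by $r_k$ if $k_0$ is large. Those of the second term are bounded by $r_kb/2$. Hence $|\xi_j|\leq br_k$.

Write $\xi_j=r_k\alpha_j+\theta_j$ with $0\leq\theta_j<r_k$. We define the $j$-th coordinate of $\Psi_k(\eps,a)$ as $\alpha_j+1$ on the first $\theta_j$ elements of $\ca_k$ for the lexicographic order, and as $\alpha_j$ on the others. Then $\Psi_k$ takes its values in $E$ and (\ref{Eword}) holds.

To compute $\Psi_k$, it is enough to compare each $a_i$ with the $i$-th digits of at most $n\,\sharp E$ fixed elements of $\ca_k$. These comparisons have at most $B$ outcomes, which we number to obtain $\cl_{k,i}$.
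\end{proof}

From now on we identify $E$ with a subset of $\{0,\dots,B-1\}$, the zero letter being $0$. We put $\Psi_k(\ell,a)=0$ when $\ell\notin E$.

\section{A hierarchy of shears}\label{Sshears}

We use the coordinates $x_0,\dots,x_m$ and the sup norm on $\R^d$. A {\em step} of level $k$ is given by a {\em phase} $c\in\Z/b\Z$ and a {\em mode} $\mu\in\{\text{open},\text{closed}\}$. Each phase {\em reads} one coordinate $\iota(c)$, which depends neither on $k$ nor on $\mu$. We will construct smooth maps
$$\phi^\mu_{k,c}:\R\to\R^d,\qquad w^\mu_{k,c}:\R\to[0,1],$$
the component $\iota(c)$ of $\phi^\mu_{k,c}$ being zero. The {\em shear} of the step is
$$S^\mu_{k,c}(x)=x+\phi^\mu_{k,c}(x_{\iota(c)}),$$
and its {\em penalty} at $x$ is $w^\mu_{k,c}(x_{\iota(c)})$.

\subsection{Registers}
We put $\rho=\frac1{100}$ and
$$R_{k,i}=bB^dN_{k,i},\qquad D_{k,0}=400bR_{k,0},\qquad D_{k,1}=\dots=D_{k,m}=D_k=400bR_{k,m}.$$
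Observe that $D_{k,0}\leq D_k$ and that
\begin{equation}\label{ED}
D_{k,0}\leq Ck^p,\qquad 2^k\leq D_k\leq CZ_k\leq Ck^p2^k.
\end{equation}
To look at $x\in\R^d$ at level $k$ is to write
$$D_{k,i}\,x_i=q_i+y_i,\qquad q_i\in\Z,\quad -\tfrac12\leq y_i<\tfrac12 .$$
The $q_i$ are the {\em registers} and $y$ is the {\em remainder}. The remainder is in turn considered as a point of level $k+1$. Each register is decomposed into {\em fields}:
$$q_i=c_i+b\,(s_{i,0}+Bs_{i,1}+\dots+B^ms_{i,m})+bB^da_i,$$
where $0\leq c_i<b$, $0\leq s_{i,j}<B$ and $a_i\in\Z$. The {\em slow part} of $q_i$ is $q_i-c_i$.

\begin{notas}
\begin{itemize}
\item $c_0$ is the {\em clock}; it will be the phase of level $k+1$;
\item $a=(a_0,\dots,a_m)$ is the {\em counter};
\item $u_j=s_{0,j}$ and $f=s_{1,1}$ are used for intermediate results;
\item $\ell=s_{1,0}$ is the {\em output}, and $\ell'$ is the output of $y$ at level $k+1$, which depends only on $y_1$;
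\item $c^\pm\in\{0,\dots,b-1\}$ is $c\pm1$ modulo $b$, and $[\,\cdot\,]$ is $1$ for a true statement and $0$ for a false one;
\item $J_0$ is the identity of $\R^d$ and, for $i\geq1$, $J_i$ is the quarter turn $(y_0,y_i)\mapsto(y_i,-y_0)$.
\end{itemize}
\end{notas}

To add a number to a field means to add the corresponding multiple of this number to the register.

\subsection{The instructions}
Here are the instructions of the phases $0,\dots,b-1$, in this order. Those marked {\em slow} are carried out in the open mode, and do nothing in the closed mode. We omit the index $k$ in $N_{k,i}$ and $\cl_{k,i}$.
\begin{enumerate}
\item\label{Itest} {\em Tests.} For $i=0,\dots,m$, read $i$ and move nothing.
\item\label{Igather} {\em Slow.} For $i=1,\dots,m$, read $i$ and add $\cl_i(a_i)$ to $u_i$. For $i=1$, also add $\ell'$ to $u_0$.
\item\label{Iwrite} {\em Slow.} Read $0$ and add $\Psi_k(u_0,a)$ to $\ell$. Read $0$ again and subtract $\Psi_k(u_0,a)$ from $\ell$. Here $\Psi_k$ is computed from $u_0$, $a_0$ and $u_1,\dots,u_m$, the latter standing for the $\cl_i(a_i)$.
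\item\label{Iungather} {\em Slow.} Repeat (\ref{Igather}) with the opposite signs.
\item\label{Iflags} {\em Slow.} For $i=1,\dots,m$, read $i$ and add $[a_i=N_i-1]$ to $u_i$.
\item\label{Icopy} Read $0$ and add $c_0$ to $c_1,\dots,c_m$.
\item\label{Iturn} For $i=1,\dots,m$: read $i$ and add $y_i$ to $y_0$; read $0$ and subtract $y_0$ from $y_i$; read $i$ and add $y_i$ to $y_0$. Each of these three operations is done only if $\iota(c_j)=i$, where $j$ is the coordinate being read.
\item\label{Icall} {\em Call.} Read $0$ and add $J_{\iota(c_0)}\phi^{\mu'}_{k+1,c_0}(y_0)$ to $y$. The mode $\mu'$ is open if and only if $\mu$ is open, $a_0=N_0-1$ and $u_1=\dots=u_m=1$.
\item\label{Iback} Repeat (\ref{Iturn}) with the opposite signs.
\item\label{Iclock} Read $1$ and add $c_1^+-c_1$ to $c_0$. Read $0$ and subtract $c_0^-$ from $c_1,\dots,c_m$.
\item\label{Iinc} {\em Slow.} Read $0$, add $1-N_i[u_i\neq0]$ to $a_i$ for every $i\geq1$, and add $[a_0=N_0-1]$ to $f$.
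\item\label{Iinc2} {\em Slow.} For $i=1,\dots,m$, read $i$ and subtract $[a_i=0]$ from $u_i$. For $i=1$, also add $1-N_0[f\neq0]$ to $a_0$.
\item\label{Iinc3} {\em Slow.} Read $0$ and subtract $[a_0=0]$ from $f$.
\end{enumerate}
There are $11m+9=b$ instructions. The functions $\cl_i$ and $\Psi_k$ are extended by $0$ where their arguments make no sense. If all the $c_j$ are equal to $c$, then (\ref{Iturn}) applies $J_{\iota(c)}$ to $y$ and (\ref{Iback}) applies its inverse.

An instruction that reads $i$ adds to $q+y$ a vector $G(q_i,y_i)\in\R^d$ such that $G_i=0$ and $|G_j|\leq R_{k,j}$. For the call, $G_0=0$ because $(J_{\iota(c)}y)_0=y_{\iota(c)}$ for every $y$.

We fix smooth functions $\chi,\vartheta:\R\to[0,1]$ with the following properties:
\begin{itemize}
\item $\chi=1$ on $[-\frac13,\frac13]$ and its support is in $(-\frac12,\frac12)$;
\item $\vartheta=1$ on $[-2\rho,2\rho]$ and its support is in $(-3\rho,3\rho)$.
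\end{itemize}
The $j$-th component of the map $\phi$ of the step is
\begin{equation}\label{Ephi}
\phi_j(x_i)=\frac1{D_{k,j}}\sum_{|q|\leq2bR_{k,i}}\chi(D_{k,i}x_i-q)\,G_j(q,D_{k,i}x_i-q).
\end{equation}
For the two instructions that use $\ell'$, the vector $G$ depends on $y_1$ through the integer $\nu$ closest to $D_{k+1}y_1$. In (\ref{Ephi}) we then replace it by $\sum_\nu\chi(D_{k+1}y_1-\nu)G(q,\nu)$.

Thus $|\phi|\leq\frac1{400b}$. The shear does exactly what the instruction says if $|q_i|\leq2bR_{k,i}$ and $|y_i|\leq\frac13$, provided that $\dist(D_{k+1}y_1,\Z)\leq\frac13$ when $\ell'$ is used.

Only the tests and the call have a non-zero penalty.
\begin{itemize}
\item The test of the coordinate $i$ {\em accepts} the values $0\leq q_i<R_{k,i}$ such that $c_i=0$ if $i\geq1$ and, in the open mode, such that $s_{i,0}=\dots=s_{i,m}=0$. Its penalty is $1$ if $q_i$ is not accepted. Otherwise it is $1-\vartheta(y_i)$ for $i\neq1$, and $1-\vartheta(y_1)\sum_\nu\vartheta(D_{k+1}y_1-\nu)$ for $i=1$.
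\item The penalty of the call is $D_k^{-1}\chi(y_0)\,w^{\mu'}_{k+1,c_0}(y_0)$ if $|q_0|\leq2bR_{k,0}$, and $0$ otherwise.
\end{itemize}

\subsection{Smoothness}
The call of each level refers to the next level. The system {\em truncated at $K$} is obtained by giving a zero $\phi$ and a zero penalty to the call of level $K$. All its steps of levels $k\leq K$ are then defined by descending induction.

\begin{proposition}\label{Psmooth}
When $K\to\infty$, the functions $\phi^\mu_{k,c}$ and $w^\mu_{k,c}$ of the truncated systems converge in every $C^s$ norm. Their limits are smooth and satisfy the relations of the previous subsection.
\end{proposition}

\begin{proof}
Apart from the calls, the functions of level $k$ do not depend on $K$, and their $C^s$ norms are at most $C_s(D_kD_{k+1})^s$. The functions of the call of level $k$ depend linearly on those of level $k+1$. The call reads the coordinate $0$ and changes only the others, so this linear map has norm at most $C_sD_{k,0}^s/D_k$ in $C^s$. Hence, at level $k$, the truncations at $K$ and $K+1$ differ in $C^s$ by at most
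$$C_s(D_{K+1}D_{K+2})^s\prod_{j=k}^K\frac{C_sD_{j,0}^s}{D_j}.$$
By (\ref{ED}), for fixed $k$ and $s$ this is bounded by $C^K(K!)^{ps}2^{-K^2/2}$, which is summable in $K$.
\end{proof}

\section{Pseudo-orbits of the shears}\label{Schains}

\begin{defi}
A {\em chain} of level $k$ is a sequence $\big(x(j)\big)$ in $\R^d$, indexed by an interval of $\Z$, together with a mode $\mu_j$ for each step from $x(j)$ to $x(j+1)$. The phase of this step is $j$ modulo $b$.
\begin{itemize}
\item The {\em defect} $\delta_j$ of the step is the maximum of $|x(j+1)-S^{\mu_j}_{k,j}(x(j))|$ and of its penalty at $x(j)$. In an {\em $\eta$-chain}, all the defects are at most $\eta$.
\item A {\em period} is a block of $b$ consecutive steps of the chain that starts at phase $0$.
\item The chain is {\em regular} if its open steps are those of one residue class modulo $P_k$.
\item A {\em cycle} of a regular chain is a block of $bP_k$ consecutive steps that starts with an open step of phase $0$. It is {\em certified} if the next cycle also belongs to the chain.
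\end{itemize}
\end{defi}

As $P_k\equiv1$ modulo $b$, a cycle contains exactly $b$ open steps, and their phases are $0,1,\dots,b-1$ in this order. At level $k_0$, all the steps of a regular chain are open and the cycles are the periods.

\subsection{Periods and cycles}

\begin{lemma}\label{Lperiod}
There exists $C_0>1$, depending only on $n$, with the following property. Let $\eta\leq\eta_k:=(C_0^2D_kD_{k+1})^{-1}$ and consider a period of an $\eta$-chain of level $k$.
\begin{enumerate}
\item All the remainders satisfy $|y|\leq\frac14$ and the registers change exactly as the instructions say. The clock goes from some value $c$ to $c^+$, and the slow parts change only at open steps.
\item Let $x'$ be the image by $J_{\iota(c)}^{-1}$ of the remainder just before the call, and let $\mu'$ be the mode of level $k+1$ used in the call. The remainders at the beginning and at the end of the period are $\frac12C_0D_k\eta$-close to $x'$ and to $S^{\mu'}_{k+1,c}(x')$ respectively. The penalty of this step of level $k+1$ at $x'$ is at most $D_k\eta$.
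\item Any value of $\ell'$ read in the period is the output of $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta'=D_k\eta$, so that $D_{k+1}\eta'\leq C_0^{-2}$. In the coordinates $q+y$, each step differs from its shear by at most $\eta'$. The tests move nothing and their penalties are less than $1$. So, during the tests, we have $0\leq q_i<R_{k,i}$, $c_1=\dots=c_m=0$ and
\begin{equation}\label{Eplateau}
|y|\leq3\rho+b\eta',\qquad\dist(D_{k+1}y_1,\Z)\leq3\rho+bD_{k+1}\eta'.
\end{equation}

We now follow the list of instructions. Each one adds at most $R_{k,i}$ to $q_i$, so $|q_i|\leq2bR_{k,i}$ during the whole period. Up to (\ref{Icopy}), the shears add integer vectors and $y$ is changed only by the errors. Hence (\ref{Eplateau}) persists and $\ell'$ is read correctly. The slow instructions add multiples of $b$. Therefore all the $c_i$ are equal to $c$ after (\ref{Icopy}), and (\ref{Iclock}) replaces them by $(c^+,0,\dots,0)$. These two items do not change the slow parts.

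In (\ref{Iturn}), and again in (\ref{Iback}), at most three shears act. They act linearly on $y$, and their partial products have norm at most $2$. The call moves $y$ by less than $\rho$. Thus $|y|\leq8\rho+O(\eta')$ at all times, with a constant that depends only on $n$. This is less than $\frac14$ if $C_0$ is large, so every shear does what its instruction says.

Finally, let $J=J_{\iota(c)}$. The shear of the call maps the remainder $Jx'$ exactly to
$$Jx'+J\phi^{\mu'}_{k+1,c}\big(x'_{\iota(c)}\big)=JS^{\mu'}_{k+1,c}(x').$$
The errors made before and after the call amount to $O(\eta')$. The penalty of the call is $D_k^{-1}$ times that of the step of level $k+1$. This proves (2) for $C_0$ large, and (3) follows from (2) and (\ref{Eplateau}).
\end{proof}

Hence the points $x'$ of the successive periods, numbered in accordance with the clock, form a $C_0D_k\eta$-chain of level $k+1$. It has one step for each period. When the initial chain is regular, we keep only the steps that come from certified cycles, and we call the result the {\em derived chain}.

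\begin{lemma}\label{Lcycle}
Consider a certified cycle of a regular $\eta$-chain of level $k$, where $\eta\leq\eta_k$. At its beginning, all the $s_{i,j}$ vanish and the counter is some $a\in\ca_k$. Let $\ell'$ be the value read in (\ref{Igather}).
\begin{enumerate}
\item At the end of the cycle, the counter is $a+{\bf 1}$.
\item The output is $\eps=\Psi_k(\ell',a)$ between the two open steps of (\ref{Iwrite}), and $0$ the rest of the time.
\item The open call of the cycle uses an open step of level $k+1$ if and only if $a=-{\bf 1}$.
\end{enumerate}
Consequently, the derived chain is regular.
\end{lemma}

We say that $\eps$ is the {\em letter} of the cycle and that $v_k(\eps)$ is its {\em vector}.

\begin{proof}
By Lemma \ref{Lperiod}, the slow parts change only at the open steps, which go once through the list of instructions. The open tests give the first claim. After (\ref{Igather}), we have $u_0=\ell'$ and $u_i=\cl_i(a_i)$, so (\ref{Iwrite}) writes $\eps$ and erases it.

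Let $\ell''$ be the value read in (\ref{Iungather}). The later slow instructions add multiples of $bB$ to $q_0$. So if $\ell''\neq\ell'$, the field $u_0$ does not vanish at the beginning of the next cycle. This contradicts the open test of the coordinate $0$ in that cycle. Hence all the $u_j$ vanish after (\ref{Iungather}).

After (\ref{Iflags}), we have $u_i=[a_i=N_i-1]$ for $i\geq1$, which gives (3). Items (\ref{Iinc}) to (\ref{Iinc3}) add $1$ to each $a_i$ modulo $N_i$ and bring the $u_i$ and $f$ back to $0$. This gives (1) and (2).

As ${\bf 1}$ generates $\ca_k$, one cycle out of $r_k$ contains an open step of level $k+1$. A cycle has $P_k$ periods, so these open steps are $r_kP_k=P_{k+1}$ apart.
\end{proof}

Assume that moreover $C_0D_k\eta\leq\eta_{k+1}$, and consider a certified cycle of the derived chain. Let $j_0<\dots<j_{b-1}$ be its open steps and let $j_b$ be the first step of the next cycle. Its {\em subcycles} are the $br_k$ certified cycles of level $k$ that come after the one that calls $j_0$, up to and including the one that calls $j_b$. Consecutive cycles have disjoint and consecutive families of subcycles.

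\begin{lemma}\label{Lsum}
The vector of a certified cycle of the derived chain is the sum of the vectors of its subcycles.
\end{lemma}

\begin{proof}
For $0\leq i<b$, consider the $r_k$ subcycles that come after the one that calls $j_i$, up to and including the one that calls $j_{i+1}$. Their counters take each value of $\ca_k$ once. In a cycle, $\ell'$ is read before the open call. So all these subcycles read the output that level $k+1$ has between the steps $j_i$ and $j_{i+1}$.

By Lemma \ref{Lcycle} at level $k+1$, this output is the letter $\eps$ of the cycle for one value of $i$, and is $0$ for the others. By (\ref{Eword}), the sum of all the vectors is
$$(b-1)z_{k+1}+\big(z_{k+1}+\eps\cdot e^{k+1}\big)=v_{k+1}(\eps).\qedhere$$
\end{proof}

\subsection{The main estimate}
We put
$$\sigma_k=\eta_k\prod_{k_0\leq j<k}(C_0D_j)^{-1}.$$
This sequence is decreasing. By Lemmas \ref{Lperiod} and \ref{Lcycle}, a regular $\sigma_k$-chain of level $k_0$ can be derived until we obtain a regular $\eta_k$-chain of level $k$.

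The following bound is the reason for our choice of parameters. The numbers $r_k$, $k^{3\tau}$, $D_k$, $D_{k+1}$ and $D_{k+2}$ are at most $C^k$. By (\ref{ELambda}), (\ref{Evect}) and (\ref{ED}), we have
\begin{equation}\label{Eseries}
\sum_k\frac{r_k\Delta_k}{\sigma_{k+1}^2}\leq\sum_kC^k\prod_{k_0\leq j<k}\frac{(C_0D_j)^2}{j^2Z_j^2}\leq\sum_kC^k\prod_{k_0\leq j<k}\frac C{j^2}<\infty.
\end{equation}

\begin{proposition}\label{Pmain}
Consider a finite regular $\sigma_{k_0}$-chain of level $k_0$ with defects $\delta_j$. Let $\Sigma$ be the sum of the vectors of its certified cycles. Then
$$|\Sigma^\perp|\leq C\Big(1+\sum_j\delta_j^2\Big).$$
\end{proposition}

\begin{proof}
We measure time in periods of level $k_0$. Each step of an iterated derived chain takes place during a call of the previous level, hence at a well defined time. Consecutive cycles of level $k$ start $T_k$ apart.

For each level $k$, we remove the steps such that $\delta_j>\sigma_k$. Their number $\nu_k$ is at most $\sigma_k^{-2}\sum\delta_j^2$. The remaining pieces are $\sigma_k$-chains, and we derive each of them up to level $k$. Let $\cg_k$ be the set of all the certified cycles of level $k$ that we obtain, and let $\Sigma_k$ be the sum of their vectors. Then $\Sigma_{k_0}=\Sigma$, and $\Sigma_k=0$ for $k$ large because the chain is finite. Two cycles of $\cg_k$ start at least $T_k$ apart.

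When we restrict a chain of level $j$ to its certified cycles and derive it, we lose a time at most $3T_j$ at each end. So the certified cycles of level $k$ cover the time interval of their piece, except for at most $3\sum_{j\leq k}T_j\leq4T_k$ at each end.

Each piece at level $k+1$ is contained in a piece at level $k$, and derivation is compatible with passing to a subchain. Hence the subcycles of the elements of $\cg_{k+1}$ are distinct elements of $\cg_k$. Any other element of $\cg_k$ starts at a distance at most $10T_{k+1}$ from an end of the initial chain or from a step with $\delta_j>\sigma_{k+1}$. As $T_{k+1}=br_kT_k$, there are at most $Cr_k(1+\nu_{k+1})$ such cycles. By Lemma \ref{Lsum} and (\ref{Evect}),
$$|(\Sigma_k-\Sigma_{k+1})^\perp|\leq Cr_k\Delta_k(1+\nu_{k+1})\leq C\,\frac{r_k\Delta_k}{\sigma_{k+1}^2}\Big(1+\sum_j\delta_j^2\Big).$$
We sum over $k$ and use (\ref{Eseries}).
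\end{proof}

\subsection{Exact orbits}
The three lemmas above also hold, with the same proofs, for the levels $k\leq K$ of the system truncated at $K$. One only omits the statements about a chain of level $K+1$.

\begin{proposition}\label{Pexact}
The system truncated at $K$ has a regular $0$-chain of level $k_0$ indexed by $\Z$. At all its points, $0\leq q_i<R_{k_0,i}$ and $|y|\leq2\rho$.
\end{proposition}

\begin{proof}
We construct such a chain at each level $k=K,\dots,k_0$ by descending induction. The bounds on $q$ and $y$ imply that $|x(j)|\leq\rho$.

Let $\big(x'(s)\big)$ be the chain of level $k+1$, and assume that its open steps are the $s\equiv s_0$ modulo $P_{k+1}$. For $k=K$, we take $x'(s)=0$ and $s_0=0$. Let $c_*$ be the phase of the call. At level $k$, we declare open the steps $j\equiv bs_0+c_*$ modulo $P_k$. The open calls then take place in the periods $s_0+iP_k$, $i\in\Z$, where the period $s$ is the one that starts at the step $bs$.

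The period $s$ starts with the clock $s$ modulo $b$, with $c_1=\dots=c_m=0$ and with the remainder $x'(s)$. The cycle that contains the period $s_0+iP_k$ starts with the counter $(i-1){\bf 1}$ and with all the $s_{i',j}$ equal to $0$. Inside the periods and the cycles, we follow the instructions.

These prescriptions are consistent. No open call lies between (\ref{Igather}) and (\ref{Iungather}), so the two readings of $\ell'$ in a cycle agree. As in Lemma \ref{Lcycle}, the cycle then ends with the next counter and with zero fields $s_{i',j}$, and the registers stay in $[0,R_{k,i'})$. The mode $\mu'$ is open exactly when $i\equiv0$ modulo $r_k$, i.e. in the periods $s\equiv s_0$ modulo $P_{k+1}$. So the period $s$ ends with the remainder $x'(s+1)$.

As $|x'(s)|\leq\rho$, the remainders are bounded by $2\rho$. The bound on the remainders of level $k+1$ gives $\dist(D_{k+1}x'_1(s),\Z)\leq2\rho$. Hence the tests have zero penalty, and so do the calls by the induction hypothesis.
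\end{proof}

\section{Proof of Theorem \ref{Tmain}}\label{Sproof}

\subsection{The metric}
We choose a primitive integer linear form $t$ that is positive at $h^1$ and $h^2$. We complete it into integer coordinates $(t,x)$ on $\R^n=\R\times\R^d$.

We apply the previous sections twice, to $h=\lambda h^1$ and to $h=\lambda h^2$, and obtain two {\em systems}. By (\ref{Evect}), $|v_{k_0}(\eps)-h|$ has a bound that does not depend on $h$. So for $\lambda$ large, all the integers $t(v_{k_0}(\eps))$ are positive. Let $t_*$ be the largest of them.

In $\T^d$ we choose $2t_*$ disjoint closed cubes of the same size. Each system receives $t_*$ of them, denoted by $\Omega^0,\dots,\Omega^{t_*-1}$. Each cube is identified with $[-\frac12,\frac12]^d$ by a homothety.

For every $q\in\Z^d$ such that $0\leq q_i<R_{k_0,i}$ and whose output $\ell$ is in $E$, we put $v(q)=v_{k_0}(\ell)$. For $0\leq j<t(v(q))$, we denote by $Q^j_q(\varrho)$ the box
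$$\{x\in\Omega^j;\ \forall i,\ |D_{k_0,i}\,x_i-q_i|\leq\varrho\}.$$

We divide the time interval $[0,1]$ into $b+2$ equal {\em slots}. In each slot, let $\zeta(t)\geq0$ be a smooth function with integral $1$ whose support is in the interior of the slot. We define a vector field $X(t,x)$ and a function $W(t,x)\geq0$ on $\T^d$, both smooth and $1$-periodic in $t$.
\begin{itemize}
\item The first $b$ slots correspond to $b$ consecutive phases $c$, starting with the second step of (\ref{Iwrite}). In the cube $\Omega^0$ of each system, we put
$$X=\zeta(t)\psi(x)\,\phi^{\rm open}_{k_0,c}(x_{\iota(c)}),\qquad W=\zeta(t)\psi(x)\,w^{\rm open}_{k_0,c}(x_{\iota(c)}).$$
Here $\psi\geq0$ is smooth, equal to $1$ on $[-\frac14,\frac14]^d$ and supported in the interior of $\Omega^0$. Elsewhere $X=0$ and $W=0$. On $[-\frac18,\frac18]^d$, the flow across the slot is the shear of the step, and the integral of $W$ along the flow line is its penalty.
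\item In the next slot, $X=0$ and $W=\zeta(t)w_*(x)$. The smooth function $w_*\geq0$ vanishes on the boxes $Q_q^j(\frac1{10})$ and is equal to $1$ outside the boxes $Q_q^j(\frac14)$.
\item In the last slot, $W=0$ and the flow of $X$ translates each box $Q_q^j(\frac13)$ onto $Q_q^{j+1}(\frac13)$, where $j$ is taken modulo $t(v(q))$. For each $q$, we require that the sum over $j$ of these translations, computed in the universal cover, be the $x$-component of $v(q)$. Such an $X$ exists because $d\geq2$ (Appendix \ref{AppB}).
\end{itemize}
Our metric on $\T^n=\T\times\T^d$ is
$$g=(1+W^2)\,dt^2+|dx-X\,dt|^2,$$
where $|\cdot|$ is now the Euclidean norm.

\subsection{The lower bound}
The {\em excess} $A$ of a curve $\gamma$ in $\R^n$ is its length minus the variation of $t$ along it. It is additive. If $\gamma$ has unit speed, then
\begin{equation}\label{Eexcess}
A=\frac12\int\Big((\dot t-1)^2+|\dot x-X\dot t|^2+W^2\dot t^2\Big)\geq0.
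\end{equation}

\begin{lemma}\label{Lslot}
Assume that $\gamma$ goes from the beginning of a slot to its end, with excess $A\leq1$. Consider the flow line of $Y=(1,X)$ across the slot that has the same initial point. Then the two final points are $C\sqrt A$-close, and the integral of $W$ along the flow line is at most $C\sqrt A$.
\end{lemma}

\begin{proof}
We parametrize $\gamma$ by arclength. Its length is $\frac1{b+2}+A\leq2$. As $X$ and $W$ are bounded, (\ref{Eexcess}) and the Cauchy-Schwarz inequality give
$$\int\big(|\dot\gamma-Y(\gamma)|+W(\gamma)\big)\leq C\sqrt A.$$
By Gr\"onwall's lemma, $\gamma$ stays $C\sqrt A$-close to the flow line. The two durations differ by $A$, and $W$ is Lipschitz. This gives the result.
\end{proof}

\begin{proposition}\label{Pcurve}
If a curve in $\R^n$ has excess $A$ and displacement $z$, then $|z^\perp|\leq C(1+A)$.
\end{proposition}

\begin{proof}
We cut the curve at the first time it reaches each of the slot boundaries that lie above its initial value of $t$. We obtain an initial piece, a final piece and some {\em crossings} of slots, whose excesses are denoted by $A_i$. On each of these pieces $t$ increases by at most $1$, so the length of the piece is at most $1$ plus its excess.

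Let $A_*>0$ be small. A crossing is {\em bad} if $A_i>A_*$. There are at most $A/A_*$ bad crossings. Together with the two end pieces, they have a total displacement at most $C(1+A)$. The other crossings form at most $1+A/A_*$ runs of consecutive crossings. It is enough to prove that the displacement $z_*$ of such a run satisfies
\begin{equation}\label{Erun}
|z_*^\perp|\leq C\Big(1+\sum A_i\Big),
\end{equation}
where the sum is over the crossings of the run.

We apply Lemma \ref{Lslot} with $A_*$ small. Each time the run enters the slot that carries $w_*$, it lies in a box $Q^j_q(\frac14)$. It is then translated as prescribed, up to a small error. If it arrives in a cube $\Omega^{j'}$ with $j'\neq0$, it hardly moves until the next translation. If it arrives in $\Omega^0$, it lies in $[-\rho,\rho]^d$ and undergoes the $b$ shears, up to small errors. It remains in $[-\frac18,\frac18]^d$ during this time because $|\phi|\leq\frac1{400b}$.

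Hence the run stays with one system. After we discard a bounded number of crossings at each end, its successive positions in $\Omega^0$ at the beginnings of the first $b$ slots form a regular chain of level $k_0$. Each defect is at most $C\sum\sqrt{A_i}$, where this sum is over a bounded number of neighbouring crossings, and each crossing is used a bounded number of times. So we have a $\sigma_{k_0}$-chain if $A_*$ is small, and $\sum\delta_j^2\leq C\sum A_i$.

Each tour through the boxes $Q_q^j$ takes the curve from one lift of the chart $\{0\}\times\Omega^0$ to its translate by $v(q)$. This tour takes place between the two steps of (\ref{Iwrite}). So, in a certified cycle, $v(q)$ is the vector of the cycle by Lemma \ref{Lcycle}. Therefore $z_*=\Sigma+O(1)$, and (\ref{Erun}) follows from Proposition \ref{Pmain}.
\end{proof}

Consider a loop of length $l$ in the class $z\in\Z^n$. If we run through it $N$ times, Proposition \ref{Pcurve} gives $N|z^\perp|\leq C\big(1+N(l-t(z))\big)$. Letting $N$ tend to infinity, we obtain $l\geq t(z)+\kappa|z^\perp|$ with $\kappa=1/C$. By homogeneity and continuity,
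\begin{equation}\label{Elower}
\forall z\in\R^n,\quad\|z\|\geq t(z)+\kappa|z^\perp|.
\end{equation}

\subsection{The upper bound}\label{ssupper}
Let $X_K$, $W_K$ and $g_K$ be defined as above from the systems truncated at $K$. By Proposition \ref{Psmooth}, they converge uniformly to $X$, $W$ and $g$.

We fix one of the two systems, with its vector $h$. The chain of Proposition \ref{Pexact} gives a flow line of $(1,X_K)$ along which $W_K=0$. Its excess for $g_K$ vanishes. Choose a cycle of level $K$ of this chain, with letter $\eps$. By Lemma \ref{Lsum}, $v_K(\eps)$ is the sum of the vectors of $T_K$ consecutive cycles of level $k_0$. So an arc of the flow line has displacement $v_K(\eps)+O(1)$, uniformly in $K$.

We close this arc into a loop in the class $v_K(\eps)$ by adding a segment of bounded length. As $g_K\to g$, we obtain
$$\|v_K(\eps)\|\leq\big(1+o(1)\big)\,t(v_K(\eps))+O(1).$$
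We divide by $T_K$ and use (\ref{Evect}). This gives $\|h\|\leq t(h)$.

Thus $\|h^i\|\leq t(h^i)$ for $i=1,2$. By the triangle inequality and (\ref{Elower}), the norm is equal to $t$ on the sector. If $h$ is interior to the sector, this implies that $\Pi\subset\cd(h)$. If $z\notin\Pi$, then (\ref{Elower}) gives
$$\|h+sz\|\geq\|h\|+s\,t(z)+\kappa|s|\,|z^\perp|,$$
so $z\notin\cd(h)$. Theorem \ref{Tmain} is proved.\qed

\section{Proof of Corollaries \ref{Call} and \ref{Clag}}\label{Scor}

\subsection{Proof of Corollary \ref{Call}}
Almost every $h$ is totally irrational, and then $\dim\cd(h)\geq2$ by (\ref{EBIK}). A flat metric gives the value $n$.

Let $2\leq j<n$ and $n'=n-j+2\geq3$. We write $h=(h',h'')$ with $h'\in\R^{n'}$. For almost every $h$, the vector $h'$ is non-zero and belongs to a Diophantine plane $\Pi\subset\R^{n'}$. Theorem \ref{Tmain} gives a metric on $\T^{n'}$ such that $\cd(h')=\Pi$. Its product with a flat torus has the stable norm $(\|z'\|^2+|z''|^2)^{1/2}$. For this product, $\cd(h)=\Pi\times\R^{n-n'}$, which has dimension $j$. The last statement of the corollary follows from the case $j=2$ and from (\ref{EBIK}).\qed

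\subsection{Proof of Corollary \ref{Clag}}
Let $n=d+1$. For almost every $\omega$, the vector $(1,\omega)$ belongs to a Diophantine plane $\Pi$. This plane has a basis $h^{1}=(1,\omega+\xi)$, $h^2=(1,\omega-\xi)$. We carry out the construction of Section \ref{Sproof} with $t$ equal to the first coordinate, and we put
$$L(t,x,v)=\frac12|v-X(t,x)|^2+\frac12W(t,x)^2.$$
The momentum $v-X$ satisfies an equation with linear growth, so the Euler-Lagrange flow is complete.

The $g$-length of a curve $\big(t,x(t)\big)$ is $\int\sqrt{1+2L}\,dt$. Hence its excess is at most its action. By Proposition \ref{Pcurve},
$$\forall\omega'\in\R^d,\quad\beta(\omega')\geq\kappa\dist\big((1,\omega'),\Pi\big).$$
Along the arcs of subsection \ref{ssupper}, we have $2L\leq\sup|X-X_K|^2+\sup|W-W_K|^2$, which tends to $0$. Their durations tend to infinity and their mean velocities tend to $\omega\pm\xi$. So $\beta(\omega\pm\xi)=0$, and $\beta$ vanishes on the segment $[\omega-\xi,\omega+\xi]$ by convexity.

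It follows that $\partial\beta(\omega)$ is contained in the hyperplane of the classes that vanish on $\xi$, and that it contains a neighbourhood of $0$ in this hyperplane.\qed

\appendix

\section{Some facts on Diophantine planes}\label{AppA}

For a fixed $z\neq0$, the set of the planes such that $|z^\perp|\leq\delta|z|$ has measure at most $C\delta^m$ for the invariant probability on the Grassmannian. We take $\delta=|z|^{-1-2/m}\log^{-2}(1+|z|)$. The series
$$\sum_{z\in\Z^n\setminus\{0\}}|z|^{-n}\log^{-2m}(1+|z|)$$
converges. By the Borel-Cantelli lemma, for almost every plane only finitely many $z$ satisfy this inequality. Almost every plane also contains no non-zero integer vector, and is then Diophantine. By Fubini's theorem, almost every vector belongs to a Diophantine plane.

A Diophantine plane $\Pi$ is not contained in a rational hyperplane $H$. This is clear if $m=1$. If $m\geq2$ and $\Pi\subset H$, Minkowski's theorem in $H\cap\Z^n$ gives, for every large $\Lambda$, an integer vector $z\neq0$ such that $|z|\leq C\Lambda$ and $|z^\perp|\leq C\Lambda^{-2/(m-1)}$. This contradicts the definition. So each of the countably many rational hyperplanes meets $\Pi$ in a line, and all the other directions of $\Pi$ are totally irrational.

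\section{Moving boxes in the torus}\label{AppB}

Let $d\geq2$, let $Q_1,\dots,Q_s$ be disjoint closed boxes in $\T^d$, and let $\xi_1,\dots,\xi_s\in\R^d$ be such that the boxes $Q_i+\xi_i$ are also disjoint. We need a smooth isotopy of $\T^d$, starting at the identity, whose lift ends with the translation by $\xi_i$ on the lifts of $Q_i$.

We choose smooth paths that start at the centres of the boxes and have displacements $\xi_i$. As $d\geq2$, after a small perturbation with fixed ends, no two of them are at the same point at the same time. We shrink each box towards its centre by homotheties, translate the small boxes along the paths, and expand them again. If they have been made small enough, the boxes remain disjoint during this motion. We extend their velocity field to $\T^d$ with cut-off functions. After a change of time, this field vanishes near both ends of the time interval.

\end{document}
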